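\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title[Hermitian Einstein metrics on complex projective spaces]
{Monotone evolutions and\\ inhomogeneous Hermitian Einstein metrics
on complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\ge4$, the complex projective space $\CP^n$
carries at least $\lfloor n/2\rfloor-1$ pairwise non-homothetic
inhomogeneous Einstein metrics which are Hermitian for the standard
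complex structure. Together with Ziller's metric on $\CP^3$, this
answers Berger's question on the existence of a second Einstein metric
on $\CP^n$ for all $n\ge3$. The metrics are obtained by evolving a
circle bundle over $\CP^{2k+1}\times\CP^l$. We introduce the class of
{\it monotone} solutions of the evolution equations, show that they
cannot degenerate to a sine-cone, and find by a degree argument one
which closes up smoothly. No computer assistance is used.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2} \tableofcontents

\section{Introduction}

Let $\CP^n$ be the complex projective space with its standard complex
structure. Its only K\"ahler-Einstein metric, up to scale and
automorphisms, is the Fubini-Study metric. In 1965 Berger \cite{Ber}
asked whether $\CP^n$ has any other Einstein metric (see \cite{CR} for
the history of the question). For odd $n\ge3$, Ziller \cite{Z} found
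one by shrinking the fibres of the twistor fibration over the
quaternionic projective space, and he showed that there are no further
homogeneous examples. So for even $n$ a second Einstein metric has to
be inhomogeneous.

Recently, Cao-Labora and Rodr\'iguez-V\'azquez \cite{CR} gave a
computer-assisted construction of an inhomogeneous $SO(n+1)$-invariant
Einstein metric on $\CP^n$ for $3\le n\le7$. This settles Berger's
question for $n=4$ and $n=6$. Their numerical search finds no metric
with that symmetry for $n\ge8$. Their metrics are not Hermitian, and
they record as an open question whether every Hermitian Einstein
metric on $\CP^n$ is homogeneous. For $n=2$ this is so by a theorem of
LeBrun \cite{L}.

The purpose of this paper is to answer both questions for all $n\ge4$.
We prove (see Theorem~\ref{main}) that, whenever
$$
n=2k+l+2,\qquad k\ge1,\quad l\ge0,
$$
there is an inhomogeneous Hermitian Einstein metric on $\CP^n$ which is
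invariant under $Sp(k+1)\times U(l+1)$. Different values of $k$ give
non-homothetic metrics, so the number of metrics obtained grows
linearly with $n$.

Fern\'andez, Ivanov, Mu\~noz and Ugarte
\cite{FIMU} describe nearly K\"ahler and nearly parallel
$G_2$-metrics as evolutions of a structure on a hypersurface, and they
single out the solution given by the sine-cone
$$
dt^2+\sin^2t\ g_0
$$
over an Einstein metric $g_0$, which is compact with two conical
singularities. We use a similar description for the Einstein equation
itself. In our setting the sine-cone is the main possible degeneration
of the solutions that we need, and the proof depends on excluding it.

To this end, in Section~\ref{evol} we write the evolution equations
for a circle bundle over $\CP^{2k+1}\times\CP^l$. Hermitian metrics of
this kind over products of K\"ahler-Einstein manifolds were studied in
\cite{WW}; here the metric on $\CP^{2k+1}$ is neither K\"ahler nor
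Einstein. For $l=0$ the equations were investigated numerically in
\cite{HYI}, and on non-compact manifolds in \cite{Chi1}. In
Section~\ref{mono} we define {\em monotone} solutions, for which the
principal curvatures of the hypersurfaces stay in a fixed order, and
we show that the way in which a solution ceases to be monotone depends
continuously on its initial data.

In Section~\ref{cones} we study the conical ends of monotone
solutions, and exclude the degeneration to a sine-cone (see
Proposition~\ref{sine}) by an eigenvalue estimate for a $2\times2$
matrix. The use of the linearization along a sine-cone to produce
Einstein metrics is due to B\"ohm \cite{Bo}; see also
\cite{Chi2,FH,NW}. The exclusion of intermediate equilibria by means
of a Perron-Frobenius vector is borrowed from the theory of monotone
travelling waves \cite{VVV}.

In Section~\ref{param} we choose a box of initial data and determine
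the behaviour of the solutions on its faces. Finally, in
Section~\ref{metrics} we obtain the metrics by a degree argument in
the spirit of Wa\.zewski \cite{Wa}, and show that they are
inhomogeneous and distinct.

\section{Evolution equations on circle bundles}\label{evol}

Fix $k\ge1$ and $l\ge0$, and put $n=2k+l+2$ and $m=2n-1$. The letter
$K$ denotes positive constants which depend only on $k$ and $l$.

Write the points of $\CP^n$ as $[v:w]$, with $v\in\HH^{k+1}$ and
$w\in\CC^{l+1}$. The group $Sp(k+1)\times U(l+1)$ has the two singular
orbits $\CP^{2k+1}=\{w=0\}$ and $\CP^l=\{v=0\}$. The function
$s=\log(|w|/|v|)$ identifies their complement with $\RR\times M^m$,
where
$$
M=(S^{4k+3}\times S^{2l+1})/U(1)
$$
is a circle bundle over $\CP^{2k+1}\times\CP^l$. The difference of the
standard contact forms of the two spheres is a connection form
$\theta$ on $M$. Let $g_l$ and $g_V+g_H$ be the Fubini-Study metrics
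of holomorphic sectional curvature $4$ on $\CP^l$ and $\CP^{2k+1}$,
where $g_V$ and $g_H$ are the vertical and horizontal parts for the
twistor fibration $\CP^{2k+1}\to\mathbb{HP}^k$. We consider the metrics
\begin{equation}\label{g}
g=dt^2+f^2\,\theta^2+a^2g_V+b^2g_H+c^2g_l,
\end{equation}
where $f,a,b,c$ are positive functions of $t$. The Fubini-Study metric
of $\CP^n$ is given by $a=b=\cos t$, $c=\sin t$, $f=\sin t\cos t$.

The shape operator $L$ of $\{t\}\times M$ has the eigenvalues
$$
\beta=b'/b,\qquad \alpha=a'/a,\qquad \varphi=f'/f,\qquad \gamma=c'/c,
$$
with multiplicities $4k,2,1,2l$. We set $H=\operatorname{tr}L$ and
\begin{gather*}
u_1=\alpha-\beta,\qquad u_2=\varphi-\alpha,\qquad u_3=\gamma-\varphi,\\
A=\frac1{a^2},\qquad C=\frac1{c^2},\qquad x=\frac{a^2}{b^2},\qquad
y=\frac{f^2}{a^2},\qquad z=\frac{f^2}{c^2}.
\end{gather*}
{\em When $l=0$, the quantities $c,\gamma,C,z$, those with subscript
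$3$, and the parameter $\omega$ below are to be omitted, together with
all conditions on them.}

The base has Ricci eigenvalues $4a^{-2}+4ka^2b^{-4}$,
$(4k+8)b^{-2}-4a^2b^{-4}$ and $(2l+2)c^{-2}$. It has no invariant
$1$-forms, so $d\theta$ is coclosed. By the formulas for Riemannian
submersions \cite[Chapter 9]{Be}, the Ricci eigenvalues of
$\{t\}\times M$ are
\begin{equation}\label{ric}
\begin{aligned}
r_b&=Ax(4k+8-4x-2xy), & r_a&=A(4-2y+4kx^2),\\
r_f&=2Ay(1+2kx^2)+2lCz, & r_c&=C(2l+2-2z),
\end{aligned}
\end{equation}
and its scalar curvature is
\begin{equation}\label{scal}
S=A\big(8-2y+16k(k+2)x-8kx^2-4kx^2y\big)+2lC(2l+2-z).
\end{equation}

\begin{pro}\label{evpro}
The metric \eqref{g} satisfies $\mathrm{Ric}=\Lambda g$, with
$\Lambda\ge0$, if and only if the {\em evolution equations}
\begin{equation}\label{ev}
\begin{aligned}
\beta'&=r_b-\Lambda-H\beta, &\qquad \alpha'&=r_a-\Lambda-H\alpha,\\
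\varphi'&=r_f-\Lambda-H\varphi, & \gamma'&=r_c-\Lambda-H\gamma
\end{aligned}
\end{equation}
hold, together with the constraint
\begin{equation}\label{con}
N^2=|L|^2+S,\qquad\text{where } N=\sqrt{H^2+(m-1)\Lambda}.
\end{equation}
If \eqref{ev} holds and $V'=HV$, then $V^2(N^2-|L|^2-S)$ is constant.
\end{pro}

\begin{proof}
These are the tangential and normal components of the Einstein
equation \cite{EW}. The mixed component is $\operatorname{div}L=0$. By
invariance it has to be checked only on the generator $X$ of the
circle action. This is a Killing field and $LX=\varphi X$, so
$(\operatorname{div}L)(X)=\operatorname{div}(LX)-\langle L,\nabla
X\rangle=0$. The last assertion follows from
$S'=-2(4kr_b\beta+2r_a\alpha+r_f\varphi+2lr_c\gamma)$.
\end{proof}

Together with
\begin{equation}\label{ev2}
A'=-2\alpha A,\quad C'=-2\gamma C,\quad x'=2u_1x,\quad y'=2u_2y,\quad
z'=-2u_3z,
\end{equation}
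the equations \eqref{ev} form a polynomial system. By a {\em solution}
we mean a solution of this system satisfying \eqref{con},
$A,C,x,y,z\ge0$ and $Az=Cy$. Each of these five functions is positive
or identically zero; we allow the latter in order to take limits.
Rescaling $t$ multiplies $L$ by a constant, and $A,C,\Lambda$ by its
square. Let $V>0$ satisfy $V'=HV$, and put $Y_i=Vu_i$. Then
\begin{equation}\label{ray}
H'=-\Lambda-|L|^2,\qquad V''=V(S-m\Lambda),
\end{equation}
and
\begin{equation}\label{Y}
\begin{aligned}
Y_1'&=VA(1-x)Q,\qquad Q=4-4(k+1)x-2y(1+x),\\
Y_2'&=V\big(2lCz-4A(1-y)(1+kx^2)\big),\\
Y_3'&=V\big((2l+2)C(1-z)-2Ay(1+2kx^2)\big).
\end{aligned}
\end{equation}
If $A,y>0$, we recover $f$ from $y=f^2A$, and \eqref{Y} reads
$Y_i'=Vf^{-2}F_i$, where $F_1=y(1-x)Q$ and
$$
F_2=2lz^2-4y(1-y)(1+kx^2),\qquad F_3=(2l+2)z(1-z)-2y^2(1+2kx^2).
$$
From \eqref{ev2} we get
\begin{equation}\label{dF}
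\begin{aligned}
-F_2'&=16ky(1-y)x^2\,u_1+8y(1-2y)(1+kx^2)\,u_2+8lz^2\,u_3,\\
-F_3'&=16ky^2x^2\,u_1+8y^2(1+2kx^2)\,u_2+4(l+1)z(1-2z)\,u_3 .
\end{aligned}
\end{equation}

\begin{pro}\label{close}
Let $f,a,b,c$ be positive on $(0,T)$, and put $\tau=T-t$. Suppose that
\begin{itemize}
\item[i)] near $t=0$, the functions $a,b,f/t,c/t$ are smooth positive
functions of $t^2$, and $f/t=c/t=1$ at $t=0$;
\item[ii)] near $\tau=0$, the functions $c,f/\tau,a/\tau,b/\tau$ are
smooth positive functions of $\tau^2$, and $f/\tau=a/\tau=b/\tau=1$ at
$\tau=0$.
\end{itemize}
Then, with $ds=dt/f$, the metric \eqref{g} extends to a smooth
Hermitian metric on $\CP^n$.
\end{pro}

\begin{proof}
The complement of $\CP^l$ is the vector bundle
$(S^{4k+3}\times\CC^{l+1})/U(1)$, with fibre norm $e^s$. By i),
$e^s/t$ is a smooth positive function of $t^2$. So, after a radial
diffeomorphism near the zero section, $t$ is the norm of the fibre
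variable $w$. For the natural connection, the tensors $t\,dt$,
$t^2\theta$ and $|\nabla w|^2=dt^2+t^2(\theta^2+g_l)$ are smooth.
Hence so is
$$
g=a^2g_V+b^2g_H+\frac{c^2}{t^2}|\nabla w|^2
+\frac{t^2-c^2}{t^4}(t\,dt)^2+\frac{f^2-c^2}{t^4}(t^2\theta)^2,
$$
where we read $c=f$ if $l=0$. The same argument applies at $\CP^l$,
with the additional smooth tensor $\tau^4g_V=|\Omega(v,\nabla v)|^2$,
where $\Omega$ is the complex symplectic form of $\HH^{k+1}$. Finally,
$g=f^2(ds^2+\theta^2)+a^2g_V+b^2g_H+c^2g_l$, and each of the four
summands is invariant under the standard complex structure.
\end{proof}

\begin{lem}\label{local}
For $\nu,\xi,\omega,\Lambda\ge0$ there is a solution on a maximal
interval $(0,T)$ such that
$$
A=\nu+O(t^2),\quad x=\xi+O(t^2),\quad y=\nu t^2+O(t^4),\quad
z=1-\omega t^2+O(t^4),
$$
\begin{equation}\label{exp}
u_1=\frac{2\nu(1-\xi)(1-(k+1)\xi)}{l+1}\,t+O(t^3),\quad
u_2=\frac1t+O(t),\quad u_3=\omega t+O(t^3).
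\end{equation}
It is given near $t=0$ by convergent series which depend continuously
on the parameters. If $\nu,\xi>0$, it satisfies condition {\rm i)} of
Proposition~\ref{close}.
\end{lem}

\begin{proof}
Write $f=te^{t^2Z_f}$, $c=te^{t^2Z_c}$, $\alpha=(t^2Z_a)'$,
$\beta=(t^2Z_b)'$, $A=\nu e^{-2t^2Z_a}$ and $x=\xi e^{2t^2(Z_a-Z_b)}$.
Put $D=t\,d/dt$, $q=2l+1$ and $\bar Z=(Z_f+2lZ_c)/q$. Up to $t^2$
times analytic functions of $t^2$, the $Z$'s, the $DZ$'s and the
parameters, the equations \eqref{ev} are
\begin{gather*}
(D+2)(D+q+1)Z_a=r_a(0)-\Lambda,\qquad
(D+2)(D+q+1)Z_b=r_b(0)-\Lambda,\\
(D+3)(D+2q)\bar Z+(D+2)(2Z_a+4kZ_b)=-\Lambda,\\
D(D+q+3)(Z_c-Z_f)=0 .
\end{gather*}
This truncated system has a unique constant solution $Z_0$ with
$Z_c-Z_f=\omega/2$. In first order form the full system is
$DZ=B(Z-Z_0)+t^2R(t^2,Z)$, where the eigenvalues of the constant
matrix $B$ are negative, except for a simple zero when $l\ge1$. Thus
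$\lambda^{-B}$ is bounded for $0<\lambda\le1$, and the equation
$$
Z(t)=Z_0+t^2\int_0^1\lambda^{1-B}R\big(\lambda^2t^2,Z(\lambda t)\big)\,
d\lambda
$$
is solved by contraction among the bounded even holomorphic functions
on a small disc, locally uniformly in the parameters. The constraint
holds by Proposition~\ref{evpro}, because $V^2(N^2-|L|^2-S)\to0$ as
$t\to0$.
\end{proof}

For these solutions we normalize $V$ by $V/t^{2l+1}\to1$ as $t\to0$.

\section{Monotone solutions}\label{mono}

\begin{defn}
We call a solution {\em monotone} on an interval if $x,y,z\le1$ and
$u_1,u_2,u_3\ge0$ there.
\end{defn}

So $\beta\le\alpha\le\varphi\le\gamma$, the functions $x,y$ are
non-decreasing, and $z$ is non-increasing. We put
$$
\kappa=\sqrt{A+lC},\qquad H_0=2\sqrt{m\Lambda}.
$$

\begin{lem}\label{tail}
A monotone solution has the following properties.
\begin{itemize}
\item[i)] $6\kappa^2\le S\le N^2$, $\ |u_i|\le2N$, $\ S\le K\kappa^2$
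and $|Y_i'|\le KV\kappa^2$.
\item[ii)] Where $\pm H\ge H_0$, we have $|H|\ge2N/\sqrt5$ and
$\pm(V\kappa)'\ge NV\kappa/6$. Hence the integral of $V\kappa^2$ over
an interval where $H\ge H_0$ (resp.\ $H\le-H_0$) is at most $6$ times
the value of $V\kappa$ at its right (resp.\ left) endpoint.
\item[iii)] If $\Lambda>0$ and the solution is monotone up to an
endpoint of its maximal interval, then this endpoint is finite. At it,
$|H|\to\infty$, $V\to0$, $V\kappa\to0$, the integral of $N$ diverges,
and $V'$ and the $Y_i$ have finite limits.
\item[iv)] If $l\ge1$ and a solution of Lemma~\ref{local} is monotone
on $(0,t]$ with $H(t)\ge H_0$, then $H(t)\le K\kappa(t)$.
\end{itemize}
\end{lem}

\begin{proof}
Part i) follows from \eqref{scal}, \eqref{con} and \eqref{Y}. If
$|H|\ge H_0$, then $N^2\le5H^2/4$. Since $\alpha$ and $\gamma$ have
multiplicity at least two, $|\kappa'|\le N\kappa/\sqrt2$. Now ii)
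follows from $2/\sqrt5-1/\sqrt2>1/6$ and $\kappa\le N$.

In iii), consider a right endpoint $T$; the other case is the same. It
is finite because $H'\le-\Lambda-H^2/m$. If $H$ were bounded near $T$,
all the variables would be bounded by \eqref{con}, and the solution
would extend. So $H\to-\infty$. Near $T$ we have $H'\ge-2H^2$, whence
$H\le-1/(2(T-t))$. The remaining assertions follow from this, ii) and
\eqref{ray}.

In iv) we have $V'(0)=0$, and $H\ge H_0$ on $(0,t]$. Therefore
$VH=V'\le\int_0^tVS\le KV\kappa$.
\end{proof}

Let $\mathcal P$ be the set of parameters with
$$
\nu>0,\qquad 0<\xi<\frac1{k+1},\qquad \omega>0,\qquad \Lambda>0 .
$$
For these, by \eqref{exp}, the five functions
\begin{equation}\label{five}
u_1,\quad 1-x,\quad u_2,\quad 1-y,\quad u_3
\end{equation}
are positive for small $t$, locally uniformly in the parameters.

\begin{defn}
For a point of $\mathcal P$, the {\em exit time} is the largest
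$t_*\le T$ such that the functions \eqref{five} are positive on
$(0,t_*)$. We call the solution {\em persistent} if $t_*=T$. We denote
by $Y_i^*$ the limit of $Y_i$ at $t_*$, and we define the {\em exit
map} by
$$
G=(G_1,G_2,G_3)=\lim_{t\to t_*}\big(Y_1-V(1-x),\ Y_2-V(1-y),\
Y_3-V\big).
$$
\end{defn}

\begin{pro}\label{exit}
The exit map is continuous on $\mathcal P$. For a persistent solution,
$Y_1^*=Y_2^*=0$ and $G=(0,0,Y_3^*)$ with $Y_3^*\ge0$. If $t_*<T$, then
the vanishing at $t_*$ of each of the functions \eqref{five} implies,
respectively,
\begin{equation}\label{signs}
G_1<0,\quad G_1>0,\quad G_2<0,\quad G_2>0,\quad G_3<0 .
\end{equation}
\end{pro}

\begin{proof}
For a persistent solution $V=O(T-t)$ by Lemma~\ref{tail}, so $1/V$ is
not integrable at $T$. But $u_1$ and $u_2$ are integrable there, since
$x,y\le1$. Hence $Y_1^*=Y_2^*=0$.

Let $t_*<T$. If $u_1$ and $1-x$ both vanished at $t_*$, then
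$x\equiv1$ by \eqref{Y} and uniqueness, which is false. The same holds
for $u_2$ and $1-y$ when $l=0$. When $l\ge1$, their simultaneous
vanishing gives $Y_2'(t_*)>0$, so that $Y_2<0$ just before $t_*$,
which is again false. This proves \eqref{signs}.

We claim that one of the functions \eqref{five} is negative just after
$t_*$. Otherwise, by analyticity, all of them are positive in a
punctured neighbourhood of $t_*$. Then $x$ and $y$ increase through
$t_*$, so $x(t_*),y(t_*)<1$. Thus some $Y_i$ is asymptotic to a
positive multiple of $(t-t_*)^{2j}$, with $j\ge1$. Let $E$ be $Q$,
$F_2$ or $F_3$, according as $i=1,2,3$. Since $Y_i'$ is a positive
analytic function times $E$, the derivative $E'$ is asymptotic to a
positive multiple of $(t-t_*)^{2j-2}$. On the other hand, $Q'\le0$ and
\eqref{dF} give $E'\le Ku_i=O((t-t_*)^{2j})$. This contradiction
proves the claim. Hence $t_*$ and $G$ are continuous where $t_*<T$.

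Finally, given a persistent solution and $\varepsilon>0$, choose $t<T$
with $H(t)<-H_0$, $V(t)<\varepsilon$ and $V\kappa(t)<\varepsilon$.
Nearby solutions satisfy the same inequalities and have $t_*>t$. On
$[t,t_*)$ they have $V<\varepsilon$, and their $Y_i$ vary by at most
$K\varepsilon$ by Lemma~\ref{tail}. So $G$ is continuous there too.
\end{proof}

We also need the corresponding fact on the boundary of $\mathcal P$.

\begin{lem}\label{limit}
Let $p_j\in\mathcal P$ converge to a parameter $p$ with $\Lambda>0$.
Suppose that $Y_i^*(p_j)=0$ and that $t_*(p_j)$ is bounded away from
zero. Then the solution of $p$ is monotone on some interval
$(0,t_\infty)$, with $0<t_\infty\le T$, and its $Y_i$ tends to zero at
$t_\infty$.
\end{lem}

\begin{proof}
We may suppose that $t_*(p_j)\to t'\in(0,\infty]$. If $t'<T$, take
$t_\infty=t'$. Otherwise the solution of $p$ is monotone on $(0,T)$.
Where $H<-H_0$, the inequality $|Y_i|\le KV\kappa$ holds for $p_j$ by
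Lemma~\ref{tail}, and hence for $p$. So we can take $t_\infty=T$.
\end{proof}

\section{Conical ends and sine-cones}\label{cones}

In this section we determine when a persistent solution closes up
smoothly, and we show that persistent solutions stay away from
sine-cones. Both results rest on the following estimate.

\begin{lem}\label{perron}
Let $l\ge1$, and consider a point $(x,y,z)\in[0,1]^3$ with $y,z>0$ and
$F_2=F_3=0$. Let $\lambda=2y^2(1+2kx^2)+2lz^2$ be the value of
$f^2r_f$ at this point. Then there are $\mu_2,\mu_3>0$ such that, for
each $\varepsilon>0$, every monotone solution satisfies
$$
(\mu_2F_2+\mu_3F_3)'\le-(\lambda-\varepsilon)(\mu_2u_2+\mu_3u_3)
$$
while $(x,y,z)$ is sufficiently close to the given point.
\end{lem}

\begin{proof}
At the given point, put
$$
P=y^2(1+2kx^2)=(l+1)z(1-z),\qquad R=lz^2=2y(1-y)(1+kx^2),
$$
so that $P,R>0$ and $\lambda=2(P+R)$. In \eqref{dF} the coefficients
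of $u_1$ are non-negative on $[0,1]^3$. The coefficients of $u_2,u_3$
form the matrix
$$
\begin{pmatrix}4R-8y^2(1+kx^2)&8R\\ 8P&4P-4(l+1)z^2\end{pmatrix}
\ \ge\
\begin{pmatrix}4R-8P&8R\\ 8P&4P-8R\end{pmatrix},
$$
where the inequality is entrywise. The largest eigenvalue of the
second matrix is
$$
-2(P+R)+\sqrt{36(P-R)^2+64PR}\ \ge\ -2(P+R)+4(P+R)=\lambda .
$$
Its off-diagonal entries are positive, so this eigenvalue has a
positive left eigenvector $(\mu_2,\mu_3)$. Since $u_i\ge0$, the lemma
follows by continuity.
\end{proof}

\begin{lem}\label{end}
Let $\Lambda>0$. Suppose that, near an endpoint of its maximal
interval, a solution is monotone, $y$ is bounded away from zero and
$N\le\mathrm{const}\cdot\kappa$. Let $x_\infty,y_\infty,z_\infty$ be
the limits of $x,y,z$ at this endpoint. Then:
\begin{itemize}
\item[i)] all the $Y_i$, as well as $fu_2$ and $F_2$, tend to zero;
\item[ii)] if $x_\infty>0$, then $fu_1$ and $F_1$ tend to zero;
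\item[iii)] if $l\ge1$ and $z_\infty>0$, then $x,y,z$ are constant.
\end{itemize}
\end{lem}

\begin{proof}
We have $|Y_i|\le2VN\to0$ by Lemma~\ref{tail}. Since $\kappa>0$ and
$Az=Cy$, we have $A>0$, and $N$, $\kappa$, $1/f$ are comparable. So
the end has infinite length in the variable $s$ given by $ds=dt/f$. In
this variable, $fL$, $\Lambda f^2$, $x$, $y$, $z$ are bounded and
satisfy a polynomial system. Therefore all their derivatives are
bounded.

As $y_\infty>0$, the function $fu_2\ge0$ is integrable in $s$, so it
tends to zero together with its derivative. The same holds for $fu_1$
if $x_\infty>0$, and for $fu_3$ if $z_\infty>0$. In each case
$F_i\to0$, because
$$
\frac{d}{ds}(fu_i)=F_i-f(H-\varphi)\,fu_i .
$$
This proves i) and ii).

In case iii), apply Lemma~\ref{perron} at the limit point. Near the
endpoint, $F=\mu_2F_2+\mu_3F_3$ is non-increasing, and it tends to
zero. So $F\ge0$ near a right endpoint and $F\le0$ near a left one.
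The function $Y=\mu_2Y_2+\mu_3Y_3\ge0$ satisfies $Y'=Vf^{-2}F$ and
tends to zero. In both cases it must vanish near the endpoint, and
hence everywhere by analyticity. Thus $y$ and $z$ are constant and
$F_3\equiv0$, which forces $x$ to be constant.
\end{proof}

\begin{pro}\label{smooth}
A persistent solution with $Y_3^*=0$ (any persistent solution, if
$l=0$) defines a smooth Hermitian Einstein metric on $\CP^n$.
\end{pro}

\begin{proof}
We have to verify condition ii) of Proposition~\ref{close}. All the
$Y_i$ vanish at $T$, so $|u_i|\le K\kappa$ near $T$ by
Lemma~\ref{tail}. Since $|L|^2\le H^2/m+K\sum u_i^2$, the constraint
gives $N\le K\kappa$, and Lemma~\ref{end} applies at $T$. The
functions $x,y,z$ are not constant, so $z_\infty=0$. Then $F_2\to0$
gives $y_\infty=1$, and $F_1\to0$ gives $x_\infty=1$ or $Q\to0$. In
the second case the decreasing function $Q$ is positive on $(0,T)$, so
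$Y_1$ is positive and increasing. This contradicts $Y_1^*=0$. Thus
$x_\infty=1$.

Next, $V\gamma\to0$ and $(V\gamma)'=V(r_c-\Lambda)=o(V\kappa^2)$, so
$f\gamma\to0$ by Lemma~\ref{tail}. Put $q=4k+3$. By \eqref{scal} we
have $f^2S\to q(q-1)$. Since $f$, $fu_1$, $fu_2$ and $f\gamma$ tend to
zero and $H<0$, the constraint gives $f'\to-1$. Hence, with
$\tau=T-t$ and $D=\tau\,d/d\tau$, the variables
$$
\log\frac f\tau,\ \log\frac a\tau,\ \log\frac b\tau,\quad
D\log\frac f\tau,\ D\log\frac a\tau,\ D\log\frac b\tau,\quad
D\log c,\quad \tau^2C,\quad \tau^2\Lambda
$$
tend to zero with $\tau$. By \eqref{ev} they satisfy an autonomous
analytic system in the time $\log\tau$. Put $\rho_1=\log(a/b)$,
$\rho_2=\log(f/a)$ and $\rho=\frac1q\log(fa^2b^{4k}/\tau^q)$. The
linearization of the system at the origin is
\begin{gather*}
(D-2)(\tau^2C)=(D-2)(\tau^2\Lambda)=0,\qquad
(D-2)(D+q+1)\rho_i=0,\\
(D+q-1)D\log c=(2l+2)\tau^2C-\tau^2\Lambda,\\
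(D+1)(D+2q-2)\rho=-2l\,D\log c-\tau^2\Lambda .
\end{gather*}
The eigenvalue $2$ is semisimple and all the others are negative. So
our trajectory lies on the analytic unstable manifold of the origin,
on which the linear part of the vector field is twice the identity.
There are no resonances, and by Poincar\'e's theorem the field on this
manifold is analytically linearizable (see \cite[\S5, \S7]{IY}).
Therefore all the variables are analytic functions of $\tau^2$
vanishing at $\tau=0$. In particular $\log c$ is analytic in $\tau^2$,
and condition ii) holds.
\end{proof}

Now we exclude the degeneration to a sine-cone.

\begin{pro}\label{sine}
Let $l\ge1$ and fix $\nu>0$. Then $\Lambda$ is bounded away from zero
on the set of persistent solutions with $\omega\le1$.
\end{pro}

\begin{proof}
Suppose that there are persistent solutions with $\Lambda_j\to0$. By
Lemma~\ref{local}, at some fixed small time all of them have $H\ge1$
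and $y\ge y_0>0$. Rescale them so that $\Lambda=m$; then the value of
$H$ at that time tends to infinity. Translate $t$ so that $H(0)=0$,
and normalize $V(0)=1$. By \eqref{con} the data at $t=0$ are bounded.
So a subsequence converges, on compact subsets of a maximal interval
$(T_-,T_+)$, to a monotone solution with $y\ge y_0$. The estimates
$$
H\le K\kappa\ \text{ where } H>H_0,\qquad
|Y_1|\le KV\kappa\ \text{ where } H<-H_0
$$
hold along the sequence, by Lemma~\ref{tail} and $Y_1^*=0$, and so
they hold in the limit. By the first of them, $A>0$ and
Lemma~\ref{end} applies at $T_-$.

If $z\equiv0$, then $C\equiv0$ and $Y_3'<0$. This is impossible, as
$Y_3\ge0$ tends to zero at $T_-$. So $z$ has a positive limit at
$T_-$, and $x,y,z$ are constant. If $x\equiv0$, then $Y_1'>0$. This is
also impossible, as $Y_1\ge0$ tends to zero at $T_+$ by the second
estimate. Hence $u_1=u_2=u_3=0$ and $H'=-m-H^2/m$. After a translation
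of $t$ by $\pi/2$, the limit is a sine-cone over an Einstein metric on
$M$, with
$$
f=f_0\sin t,\qquad V=\sin^mt,\qquad f^2r_f=(m-1)f_0^2,\qquad 0<t<\pi .
$$

Apply Lemma~\ref{perron} at the constant value of $(x,y,z)$, where
$\lambda=(m-1)f_0^2$. On any compact subinterval of $(0,\pi)$, and for
$j$ large, the positive function $Y=\mu_2Y_2+\mu_3Y_3$ of the $j$-th
solution satisfies
$$
\Big(\frac{f^2}VY'\Big)'+\frac{\lambda-\varepsilon}V\,Y\le0 .
$$
Multiplying by $\chi^2/Y$, for a test function $\chi$, and integrating
by parts, we get
$\int f^2V^{-1}(\chi')^2\ge(\lambda-\varepsilon)\int V^{-1}\chi^2$. In
the limit,
$$
\int_0^\pi(\chi')^2\sin^{2-m}t\,dt\ \ge\ (m-1)\int_0^\pi\chi^2\sin^{-m}t\,dt .
$$
Since $m>3$, cutting off near the endpoints shows that this holds also
for $\chi=\sin^{m-2}t$. But then the left side is
$(m-2)\int_0^\pi\sin^{m-4}t\,dt$, and the right side is
$(m-1)\int_0^\pi\sin^{m-4}t\,dt$, which is a contradiction.
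\end{proof}

\section{The choice of initial data}\label{param}

In this section we find a box in $\mathcal P$ on whose faces we control
the exit map. We begin with the Ricci flat solutions.

\begin{lem}\label{flat}
Suppose that a solution of Lemma~\ref{local} with $\Lambda=0$ and
$\kappa>0$ is monotone on $(0,T)$. Then $T=\infty$, the functions $V$
and $V'$ tend to infinity, and $\int^\infty V\kappa^2=\infty$.
\end{lem}

\begin{proof}
Here $H^2=N^2\ge6\kappa^2$, so $H=N$ is positive and decreasing, and
$T=\infty$. As $V''>0$, we have $V\to\infty$. By Lemma~\ref{tail},
$V'\ge V\kappa\ge\mathrm{const}\cdot V^{1/6}$ for large $t$. The last
assertion follows from $V''\le KV\kappa^2$.
\end{proof}

Suppose that $l\ge1$, and consider the solution with $\nu=\Lambda=0$
and $\omega=1$. It has $A=y=u_1=0$, and it is a metric of Taub-NUT type
on $\CC^{l+1}$. By \eqref{Y}, $Y_2$ and $Y_3$ are positive and
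increasing, so the solution is monotone and Lemma~\ref{flat} applies.
For large $t$ we have $Y_3'\ge\mathrm{const}\cdot V''$, and hence
$u_3\ge\mathrm{const}\cdot H$. It follows that $z\to0$, and then that
$Y_2/Y_3\to0$. Moreover $fu_2\le K\sqrt z\to0$ by Lemma~\ref{tail}.

Therefore, given $\eta>0$, there are $t_0,\nu_1,\Lambda_1>0$ such that
every solution with
\begin{equation}\label{top}
\omega=1,\qquad 0<\nu\le\nu_1,\qquad 0\le\Lambda\le\Lambda_1,\qquad
0\le\xi\le\frac1{k+1}
\end{equation}
has $T>t_0$ and satisfies
\begin{equation}\label{t0}
u_3>0,\ \ y<\eta\ \text{ on }(0,t_0],\qquad
z<\eta,\ \ f|u_2|<\eta,\ \ Y_2<\eta Y_3\ \text{ at }t_0 .
\end{equation}
We fix $\eta\le1/4$ small enough for the next two lemmas; it depends
only on $k$ and $l$. For $l=0$ we simply take $\nu_1=\Lambda_1=1$.

\begin{lem}\label{energy}
Consider a solution with parameters as in \eqref{top}, and with
$\Lambda=0$ if $l=0$. If it is monotone on $(0,t]$ and $H(t)\ge H_0$,
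then $y(t)<1/3$.
\end{lem}

\begin{proof}
The function $\mathcal E=\frac12(fu_2)^2+2y-y^2+\frac l2z^2$ satisfies
$$
\mathcal E'=-(H-\varphi)(fu_2)^2-4kx^2y(1-y)u_2-2lz^2(u_3-u_2),
$$
and $\mathcal E\le1/2$ implies $y<1/3$. If $l=0$, then $H=N\ge\varphi$
and $\mathcal E(0)=1/2$, so we are done.

Let $l\ge1$. If $\varphi>0$, then $3\varphi^2\le N^2$ because
$\varphi\le\gamma$. So $H\ge\varphi$ wherever $H\ge H_0$. From $t_0$
on, and as long as $y\le1/2$, the equations \eqref{Y} and $z\le1/4$
give
\begin{equation}\label{diff}
(Y_3-Y_2)'\ge V\kappa^2 ,
\end{equation}
and so $u_3\ge u_2$. Thus $\mathcal E$ is non-increasing there. By
\eqref{t0}, $\mathcal E(t_0)\le1/2$ if $\eta$ is small, and the lemma
follows.
\end{proof}

\begin{lem}\label{Y3}
Let $l\ge1$. At the points of $\mathcal P$ satisfying \eqref{top} we
have $Y_3^*>0$.
\end{lem}

\begin{proof}
Suppose that $Y_3^*=0$, so that $t_*>t_0$. Integrating \eqref{Y} over
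$(t_0,t_*)$, and using \eqref{t0} and $Y_2^*\ge0$, we get
\begin{gather*}
Y_3(t_0)+(l+1)\int VC\le(4k+2)\int VA,\\
4\int VA(1-y)\le\eta\Big(Y_3(t_0)+2l\int VC\Big).
\end{gather*}
Hence $\int VA(1-y)\le(2k+1)\eta\int VA$. If $(2k+1)\eta\le1/4$, there
are then times $t_0<t_1<t_2<t_*$ with $y(t_1)=1/3$ and $y(t_2)=1/2$,
and
\begin{equation}\label{small}
\int_{t_1}^{t_2}VA\le4(2k+1)\,\eta\int_{t_2}^{t_*}VA .
\end{equation}
By Lemma~\ref{energy}, $H<H_0$ on $[t_1,t_*)$.

Introduce the variable $\sigma$ by $d\sigma=N\,dt$, and put $h=VA/N$,
so that $VA\,dt=h\,d\sigma$. By \eqref{con} and \eqref{ray},
$|d\log h/d\sigma|\le K$. Since $H'\le-\Lambda$, the interval where
$|H|\le H_0$ has $\sigma$-length at most $K$. Where $H\le-H_0$, the
function $N$ increases. Also $-\alpha\le N/\sqrt6$, because
$\beta\le\alpha$ and $4k+2\ge6$. So in that region
$$
\frac{d\log h}{d\sigma}\le\frac{H-2\alpha}N\le
-\frac2{\sqrt5}+\frac2{\sqrt6}<0 .
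$$
It follows that $\int_{t_1}^{t_*}VA\le Kh(t_1)$. On the other hand,
$d\log y/d\sigma\le4$, so $[t_1,t_2]$ has $\sigma$-length at least
$\frac14\log\frac32$, and $h(t_1)\le K\int_{t_1}^{t_2}VA$. These
constants do not depend on $\eta$, and for small $\eta$ we contradict
\eqref{small}.
\end{proof}

\begin{lem}\label{smallL}
Fix $0<\nu\le\nu_1$ and $\omega=1$. If $\Lambda>0$ is small enough,
then $t_*<T$ and $y(t_*)<1$ for all $0<\xi<1/(k+1)$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples converging to a
parameter with $\Lambda=0$. By Lemma~\ref{energy}, the limit solution
has $y<1/3$ as long as it is monotone. Hence the exit times cannot
accumulate before its final time $T$, and it is monotone on $(0,T)$.
So Lemma~\ref{flat} applies.

If $l\ge1$, then \eqref{diff} gives $u_3\ge\mathrm{const}\cdot H$ for
large $t$, so $z\to0$ and $C=Az/y=o(A)$. For any $l$, it now follows
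from \eqref{Y} and $y<1/3$ that $Y_2'\le-V\kappa^2$ for large $t$.
Thus $Y_2\to-\infty$, which contradicts monotonicity.
\end{proof}

\begin{pro}\label{box}
There are $\nu>0$ and a box
$\mathcal B=[\xi_0,\xi_1]\times[\Lambda_0,\Lambda_1]\times[\omega_0,1]$
of parameters in $\mathcal P$ on which:
\begin{itemize}
\item[i)] $Y_1^*>0$ if $\xi=\xi_0$; $\ Y_2^*>0$ if $\Lambda=\Lambda_1$;
and $Y_3^*>0$ if $\omega=1$;
\item[ii)] no solution with $\xi=\xi_1$, with $\Lambda=\Lambda_0$ or
with $\omega=\omega_0$ is persistent;
\item[iii)] $x(t_*)<1$ if $\xi=\xi_1$; and $y(t_*)<1$ if
$\Lambda=\Lambda_0$ and $\omega=1$.
\end{itemize}
\end{pro}

\begin{proof}
The number $\Lambda_1$ is already chosen. If $\nu=0$, then $A=0$, so
$Y_2$ is positive and non-decreasing. By \eqref{exp} and
Lemma~\ref{limit}, we can fix $\nu\in(0,\nu_1]$ such that $Y_2^*>0$
for $\Lambda=\Lambda_1$, all $\xi$ and all $\omega\le1$.
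Lemma~\ref{Y3} gives $Y_3^*>0$ for $\omega=1$. Next we choose
$\Lambda_0<\Lambda_1$ by Proposition~\ref{sine} and
Lemma~\ref{smallL}. From now on
$(\Lambda,\omega)\in[\Lambda_0,\Lambda_1]\times[0,1]$.

If $\xi=0$, then $Y_1'=VA(4-2y)>0$ while the solution is monotone. By
\eqref{exp} and Lemma~\ref{limit}, $Y_1^*>0$ for all small $\xi$. This
gives $\xi_0$.

If $\xi=1/(k+1)$, then $x=\xi+O(t^4)$ and
$Q=-2\nu(1+\xi)t^2+O(t^4)$. So there is a fixed small $\delta$ with
$\delta<T$, $u_1(\delta)<0$, and $x<1$ on $(0,\delta]$. The same is
true for $\xi=\xi_1$ close to $1/(k+1)$, and then $t_*<\delta$.

Finally, if $\omega=0$, then \eqref{Y} gives
$$
u_3=-\frac{2\nu^2(1+2k\xi^2)}{l+3}\,t^3+O(t^5).
$$
So $u_3$ is negative at a fixed small time for all small $\omega$.
This gives $\omega_0$.
\end{proof}

\section{Hermitian Einstein metrics on $\CP^n$}\label{metrics}

\begin{pro}\label{zero}
The exit map has a zero in $\mathcal B$.
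\end{pro}

\begin{proof}
Let $\mathcal R$ be the face $\omega=1$ of $\mathcal B$ (so
$\mathcal R=\mathcal B$ if $l=0$). Consider on it the vector field
$W=G_1\partial_\xi-G_2\partial_\Lambda$. By Propositions~\ref{exit}
and \ref{box}, at a point of $\partial\mathcal R$ we have $t_*<T$, and
one of $u_1$, $1-x$, $u_2$, $1-y$ vanishes at $t_*$. In these four
cases put, respectively,
$$
e=-\partial_\xi,\qquad e=\partial_\xi,\qquad e=\partial_\Lambda,\qquad
e=-\partial_\Lambda .
$$
Then $\langle W,e\rangle>0$ by \eqref{signs}. By
Proposition~\ref{box}, the point is not on the side $\xi=\xi_0$,
$\xi=\xi_1$, $\Lambda=\Lambda_1$, $\Lambda=\Lambda_0$, respectively.
So $e$ does not point out of $\mathcal R$ at this point, nor at nearby
ones. A partition of unity gives a continuous field $e$ along
$\partial\mathcal R$ with these two properties. Linear interpolation
deforms $W$ to $e$, and $e$ to the field pointing to the centre of
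$\mathcal R$, through nowhere vanishing fields. Hence $(G_1,G_2)$ has
winding number $\pm1$ along $\partial\mathcal R$. For $l=0$ this
completes the proof.

Let $l\ge1$, and suppose that $G$ has no zero. Put
$I_\pm=\{(0,0,r):\pm r\ge0\}$. By Proposition~\ref{exit}, $G\in I_+$
only for persistent solutions, and $G\in I_-$ only if $Y_3^*=0$. So,
by Proposition~\ref{box}, $G$ maps $\mathcal R$ into
$\RR^3\setminus I_-$, and the other five faces into
$\RR^3\setminus I_+$. These two contractible open sets cover
$\RR^3\setminus\{0\}$. By the Mayer-Vietoris sequence, the degree of
$G:\partial\mathcal B\to\RR^3\setminus\{0\}$ is, up to sign, the
winding number of $(G_1,G_2)$ along $\partial\mathcal R$. It is
therefore non-zero, which is a contradiction.
\end{proof}

Now we can prove the main result.

\begin{thm}\label{main}
Let $n=2k+l+2$, with $k\ge1$ and $l\ge0$. Then $\CP^n$ carries an
$Sp(k+1)\times U(l+1)$-invariant Einstein metric $g_{k,l}$ of positive
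scalar curvature such that:
\begin{itemize}
\item[i)] $g_{k,l}$ is Hermitian for the standard complex structure;
\item[ii)] $g_{k,l}$ is not homogeneous;
\item[iii)] $g_{k,l}$ and $g_{k',l'}$ are homothetic only if
$(k,l)=(k',l')$.
\end{itemize}
\end{thm}

\begin{proof}
By Proposition~\ref{exit}, a zero of $G$ is a persistent solution with
$Y_3^*=0$. So Propositions~\ref{zero} and \ref{smooth} give the metric
and prove i). On every principal orbit it satisfies
\begin{equation}\label{order}
\beta<\alpha<\varphi<\gamma .
\end{equation}

Let $\mathcal I$ be the identity component of its isometry group. It
contains the circle $[v:w]\mapsto[v:e^{i\vartheta}w]$, whose fixed set
is $\CP^{2k+1}\sqcup\CP^l$. Suppose that $\mathcal I$ is transitive.
By the classification of transitive actions on projective spaces (see
\cite{O,Z}), its action is equivalent to the standard one of
$PU(n+1)$, or of $Sp(r+1)/\{\pm1\}$ with $n=2r+1$.

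In the first case the metric is a Fubini-Study metric, and the fixed
components of the circle are linear subspaces. The tubes around them
have three principal curvatures, or two if $l=0$. This contradicts
\eqref{order}.

In the second case, a circle with exactly two fixed components has two
opposite weights on $\CC^{2r+2}=E\oplus E^*$. Its connected
centralizer is the image of $U(E)$, which preserves the independent
functions $|e|/|e^*|$ and $|e^*(e)|/(|e||e^*|)$ of $[e:e^*]$. This is
impossible, because $Sp(k+1)\times U(l+1)$ commutes with the circle
and has orbits of codimension one. So ii) holds.

Consequently $\mathcal I$ has the same orbits as
$Sp(k+1)\times U(l+1)$, and the two singular orbits are determined by
the metric. The orbit $\CP^l$ is a point or has a Fubini-Study metric.
On $\CP^{2k+1}$ the two Ricci eigenvalues of the induced metric differ
by $4\nu(1-\xi)(1-(k+1)\xi)>0$. Thus $4k+2$ is the dimension of the
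only singular orbit which is not Einstein, and this proves iii).
\end{proof}

Letting $k$ run from $1$ to $\lfloor n/2\rfloor-1$, we obtain

\begin{co}
For every $n\ge4$, the space $\CP^n$ carries at least
$\lfloor n/2\rfloor-1$ pairwise non-homothetic inhomogeneous Hermitian
Einstein metrics.
\end{co}

Ziller's metric on $\CP^3$ is Hermitian, and every Hermitian Einstein
metric on $\CP^2$ is a Fubini-Study metric \cite{L}. So we also have

\begin{co}
The space $\CP^n$ carries a Hermitian Einstein metric which is not
homothetic to the Fubini-Study metric if and only if $n\ge3$. In
particular, Berger's question has an affirmative answer for all
$n\ge3$.
\end{co}

\begin{rem}
For $4\le n\le7$ the metrics $g_{k,l}$ differ from those of \cite{CR},
which have $\mathbb{RP}^n$ as a singular orbit. Our construction needs
$k\ge1$. So it says nothing about Berger's question for $\CP^2$, nor
about inhomogeneous Hermitian Einstein metrics on $\CP^3$.
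\end{rem}

\begin{thebibliography}{99}

\bibitem{Ber}
M. Berger, {\em Sur les vari\'et\'es d'Einstein compactes}, Comptes
Rendus de la IIIe R\'eunion du Groupement des Math\'ematiciens
d'Expression Latine (Namur, 1965), 35--55.

\bibitem{Be}
A.L. Besse, {\em Einstein manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem{Bo}
C. B\"ohm, {\em Inhomogeneous Einstein metrics on low-dimensional
spheres and other low-dimensional spaces}, Invent. Math. {\bf 134}
(1998), 145--176.

\bibitem{CR}
G. Cao-Labora, A. Rodr\'iguez-V\'azquez, {\em Inhomogeneous Einstein
metrics on complex projective spaces}. Preprint {\tt arXiv:2608.16880}.

\bibitem{Chi1}
H. Chi, {\em Einstein metrics of cohomogeneity one with
$\mathbb S^{4m+3}$ as principal orbit}, Commun. Math. Phys. {\bf 386}
(2021), 1011--1049.

\bibitem{Chi2}
H. Chi, {\em Positive Einstein metrics with $\mathbb S^{4m+3}$ as the
principal orbit}, Compos. Math. {\bf 160} (2024);
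{\tt arXiv:2210.13216}.

\bibitem{EW}
J.-H. Eschenburg, M.Y. Wang, {\em The initial value problem for
cohomogeneity one Einstein metrics}, J. Geom. Anal. {\bf 10} (2000),
109--137.

\bibitem{FIMU}
M. Fern\'andez, S. Ivanov, V. Mu\~noz, L. Ugarte, {\em Nearly hypo
structures and compact nearly K\"ahler $6$-manifolds with conical
singularities}, J. London Math. Soc. {\bf 78} (2008), 580--604.

\bibitem{FH}
L. Foscolo, M. Haskins, {\em New $G_2$-holonomy cones and exotic nearly
K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math.
{\bf 185} (2017), 59--130.

\bibitem{HYI}
M. Hiragane, Y. Yasui, H. Ishihara, {\em Compact Einstein spaces based
on quaternionic K\"ahler manifolds}, Class. Quantum Grav. {\bf 20}
(2003), 3933--3950.

\bibitem{IY}
Yu. Ilyashenko, S. Yakovenko, {\em Lectures on analytic differential
equations}, Grad. Stud. Math. {\bf 86}, Amer. Math. Soc., Providence,
RI, 2008.

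\bibitem{L}
C. LeBrun, {\em On Einstein, Hermitian $4$-manifolds}, J. Differential
Geom. {\bf 90} (2012), 277--302.

\bibitem{NW}
J. Nienhaus, M. Wink, {\em Einstein metrics on the ten-sphere}.
Preprint {\tt arXiv:2303.04832}.

\bibitem{O}
A.L. Onishchik, {\em Topology of transitive transformation groups},
Johann Ambrosius Barth, Leipzig, 1994.

\bibitem{VVV}
A.I. Volpert, Vit.A. Volpert, Vl.A. Volpert, {\em Traveling wave
solutions of parabolic systems}, Transl. Math. Monogr. {\bf 140},
Amer. Math. Soc., Providence, RI, 1994.

\bibitem{WW}
J. Wang, M.Y. Wang, {\em Einstein metrics on $S^2$-bundles}, Math.
Ann. {\bf 310} (1998), 497--526.

\bibitem{Wa}
T. Wa\.zewski, {\em Sur un principe topologique de l'examen de l'allure
asymptotique des int\'egrales des \'equations diff\'erentielles
ordinaires}, Ann. Soc. Polon. Math. {\bf 20} (1947), 279--313.

\bibitem{Z}
W. Ziller, {\em Homogeneous Einstein metrics on spheres and projective
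spaces}, Math. Ann. {\bf 259} (1982), 351--358.

\end{thebibliography}

\end{document}
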